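\documentclass[a4paper,10pt]{amsart}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage{amssymb,amsmath,amsthm,bbm}
\usepackage{anysize}\marginsize{22mm}{22mm}{30mm}{30mm}

\def\k{\mathbbm{k}}
\def\1{\mathbf{1}}
\def\C{\mathcal{C}}
\def\Z{\mathcal{Z}}
\def\YD{\mathcal{YD}}
\def\o{\otimes}
\def\D{\Delta}
\def\e{\varepsilon}
\def\ii{\mathrm{i}}
\def\id{\operatorname{id}}
\def\Rep{\operatorname{Rep}}
\def\Tr{\operatorname{Tr}}
\def\ord{\operatorname{ord}}
\def\coev{\operatorname{coev}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Finite Quantum Groups beyond Bosonization}
\author{Claude}
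\date{Autonomous unpublished manuscript}

\begin{abstract}
For each odd $n\ge 3$ we construct a nonsemisimple Hopf algebra of dimension $8n$ such that every finite tensor category in its Morita class has a simple projective object. No Majid algebra in this class is pointed, or has the dual Chevalley property, or is a nontrivial bosonization. Thus Nichols algebras and their liftings do not account for all finite quantum groups, even over arbitrary semisimple bases and up to Morita equivalence. The twist used in the construction also shows that the order of the antipode is not a gauge invariant, which answers a question of Etingof and Gelaki. We prove that the trace of the $k$-th power of the antipode is a gauge invariant exactly when $|k|\le 2$.
\end{abstract}

\maketitle

\section{Introduction}
We work over an algebraically closed field $\k$ of characteristic zero. The classification of finite quantum and quasi-quantum groups rests on one method. One fixes the cosemisimple part, determines the finite-dimensional Nichols algebras over it, and studies their bosonizations and liftings. Andruskiewitsch and Schneider introduced the method for quantum linear spaces \cite{as}, and Huang and Yang adapted it to Majid algebras, that is, coquasi-Hopf algebras \cite{hy}. The pointed case has since advanced a long way; see \cite{hlyy1,hlyy2,li} for nontrivial associators, \cite{ahv,aahlrv} for nonabelian groups, and \cite{x} for a proposed proof of generation in degree one. In categorical terms, the method applies to finite tensor categories with the \emph{Chevalley property}: tensor products of simple objects are semisimple. The generalization of Andruskiewitsch and Cuadra \cite{ac} gives information as long as the simple objects generate a proper tensor subcategory.

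It is natural to ask how much of the whole classification problem this covers. Many categories fail the Chevalley property, among them the representation categories of small quantum groups. But the module category of a Hopf algebra is Morita equivalent to its comodule category, so these examples are Morita equivalent to pointed categories. The same holds for everything obtained from a pointed Hopf algebra by twists, cocycle deformations and duality. The question is therefore:
\begin{quote}
Is the representation category of every finite-dimensional (quasi-)Hopf algebra Morita equivalent to a category with the Chevalley property?
\end{quote}
A positive answer would reduce the classification to semisimple data, Nichols algebras and deformations. Our main result is a negative answer, already for ordinary Hopf algebras.

\begin{theorem}\label{A}
Let $n\ge 3$ be odd. There is a Hopf algebra $H_n$ of dimension $8n$ such that every finite tensor category $\C$ Morita equivalent to $\Rep H_n$ is nonsemisimple and has a simple projective object. Consequently:
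\begin{enumerate}
\item $\C$ does not have the Chevalley property, and in particular is not pointed;
\item $\C$ is tensor generated by its simple objects;
\item if $\C$ is the comodule category of a Majid algebra $M$, then $M$ is not a bosonization $R\# M'$ with $R\ne\k$ connected graded, for any Majid algebra $M'$.
\end{enumerate}
\end{theorem}

The closest earlier result known to us is Nikshych's construction of semisimple Hopf algebras whose representation categories are not Morita equivalent to pointed ones \cite{nik}. Like him, we use an extension by a group of order two. His categories are semisimple, so they have the Chevalley property, and a different obstruction is needed here. Ostrik and Utiralova \cite{ou} found a nondegenerate braided category that is not Witt equivalent to a semisimple one. The Witt class cannot separate Morita classes, because Drinfeld centers are Witt trivial.

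The algebra $H_n$ is obtained by adjoining a twisted automorphism to a lifting of a quantum line. Its antipode behaves unusually, and this leads to our second result. Quasi-quantum groups are classified up to gauge transformations, or twists, so one needs to know which classical invariants survive them. Etingof and Gelaki asked whether the order of the antipode $S$ does \cite{eg}; see also \cite{kmn,nn}. The traces of $S$ and $S^2$ are gauge invariants \cite{kmn,lr}. Negron and Ng proved the invariance of the order, and of the traces of all powers, for Hopf algebras with the Chevalley property \cite{nn}. In a related direction, Radford and Schneider \cite{rs} showed in many cases that $\Tr(S^{2j})=0$ unless $S^{2j}=\id$. The results of \cite{nn} and \cite{rs} do not extend to all Hopf algebras.

\begin{theorem}\label{B}
\begin{enumerate}
\item The antipode of $H_n$ has order $4n$, and $\Tr(S^4)=4n\neq 0$.
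\item For all $N\ge 2$ and $d\ge 1$ there are a finite-dimensional pointed Hopf algebra and a twist $J$ of it such that $\ord S^2=N$ and $\ord (S^J)^2=Nd$. If $N=d=p$ is prime, the dimension can be taken to be a power of $p$.
\item The number $\Tr(S^k)$ is invariant under all twists of all finite-dimensional Hopf algebras if and only if $|k|\le 2$.
\end{enumerate}
\end{theorem}

These theorems mark limits of the classification program and do not complete it. In particular, we do not determine the finite-dimensional twisted Nichols algebras over nonsolvable groups.

Section 2 collects the facts we use. The Hopf algebras $H_n$ are constructed in Section 3. Theorem \ref{A} is proved in Section 4, and the proof of Theorem \ref{B} is completed in Section 5.

\section{Preliminaries}
This section fixes notation and states the results that we quote. All algebras and modules are finite-dimensional, and we write $\D(h)=h_1\o h_2$.

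\subsection{Finite tensor categories}
Let $\C$ be a finite tensor category, $\Z(\C)$ its Drinfeld center and $F:\Z(\C)\to\C$ the forgetful functor. The following facts are proved in \cite{eo,egno}.
\begin{itemize}
\item[(T1)] Morita equivalent finite tensor categories have tensor equivalent centers.
\item[(T2)] The functor $F$ is exact and faithful, preserves Frobenius--Perron dimensions, and sends projective objects to projective objects.
\item[(T3)] A simple object has Frobenius--Perron dimension at least $1$, with equality exactly when it is invertible.
\item[(T4)] $\operatorname{Ext}^1_\C(\1,\1)=0$.
\item[(T5)] $\C$ is semisimple if and only if $\Z(\C)$ is, and if and only if $\1$ is projective.
\item[(T6)] Projective and injective objects coincide. They are stable under duality and under tensoring with any object.
\end{itemize}

The next lemma is well known; compare \cite[Corollary 5.4]{egno2}.

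\begin{lemma}\label{sp}
Suppose that $\C$ has a simple projective object $Y$. Then $\C$ is tensor generated by its simple objects. If $\C$ also has the Chevalley property, then it is semisimple.
\end{lemma}
\begin{proof}
For $X$ simple, $Y^*\o Y\o X$ is projective and maps onto $X$. Every object is a quotient of a direct sum of such products. Under the Chevalley property, $\1$ is a direct summand of the projective object $Y^*\o Y$.
\end{proof}

\subsection{Yetter--Drinfeld modules and integrals}
For a Hopf algebra $H$, let $\YD(H)$ be the category of left $H$-modules and left $H$-comodules satisfying
\begin{equation}\label{yd}
h_1v_{-1}\o h_2v_0=(h_1v)_{-1}h_2\o(h_1v)_0 .
\end{equation}
It is tensor equivalent to the center of $\Rep H$, and its Frobenius--Perron dimensions are the ordinary dimensions. The algebra $H$ is itself an object of $\YD(H)$, with coaction $\D$ and action $h\triangleright y=h_1yS(h_2)$.

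The category $\YD(H)$ is the module category of a Drinfeld double $D$. The algebra $D$ contains $H$ and a copy $H'$ of the dual, whose modules are the $H$-comodules, and multiplication $H\o H'\to D$ is bijective. By \cite{rad2}, $D$ has a nonzero two-sided integral $t$. Viewed in $H\o H'$, it is left invariant under $H$ and right invariant under $H'$. Hence
\begin{equation}\label{int}
t=\Lambda\lambda,\qquad \Lambda \text{ a left integral in } H,\quad \lambda\text{ a right integral in } H'.
\end{equation}

\begin{lemma}\label{integrals}
Let $B$ be a Hopf algebra with a nonzero left integral $\Lambda$ and a nonzero right integral $\lambda$. Let $P$ be an indecomposable projective $B$-module.
\begin{enumerate}
\item If the top of $P$ is the trivial module, then $\lambda P$ is the socle of $P$. Otherwise $\lambda P=0$.
\item If the socle of $P$ is the trivial module, then $\Lambda y\ne0$ for every $y$ outside the radical of $P$.
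\end{enumerate}
\end{lemma}
\begin{proof}
Write $P=B\pi$ with $\pi$ a primitive idempotent. Both $\k\lambda$ and $\k\Lambda$ are two-sided ideals, and $P$ has simple top and simple socle.

We have $\lambda P=\k\,\e(\pi)\lambda$, and $\e(\pi)\ne0$ exactly when the top is trivial. In that case $\k\lambda$ is a simple submodule of $P$. This gives (1).

In (2) the socle is $\k\Lambda$, so $\Lambda\pi=\Lambda$. The kernel of $y\mapsto\Lambda y$ is then a submodule of codimension one in $P$, so it is the radical.
\end{proof}

\subsection{Twists}
A twist of a Hopf algebra $A$ is an invertible element $J=J^1\o J^2$ of $A\o A$ with $(\e\o\id)(J)=(\id\o\e)(J)=1$ and
\begin{equation}\label{tw}
(J\o1)(\D\o\id)(J)=(1\o J)(\id\o\D)(J).
\end{equation}
The algebra $A$ is again a Hopf algebra with coproduct $J\D(-)J^{-1}$ and antipode $S^J=US(-)U^{-1}$, where $U=J^1S(J^2)$; see \cite[Theorem 2.3.4]{maj}. It follows that
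\begin{equation}\label{eta}
(S^J)^2(a)=\eta S^2(a)\eta^{-1},\qquad \eta=US(U)^{-1}.
\end{equation}

\section{The Hopf algebras $H_n$}
In this section $n\ge3$ is odd and $\ii=\sqrt{-1}$.

\subsection{A twist for a lifted quantum line}
Let $L$ be the algebra generated by a central element $K$ and elements $\sigma,x$, with relations
\[ K^n=\sigma^2=1,\qquad \sigma x=-x\sigma,\qquad x^2=K^2-K^{-2}. \]
It has dimension $4n$. It is a Hopf algebra in which $K$ and $\sigma$ are group-like and
\[ \D(x)=x\o K^{-1}+\sigma K\o x,\qquad \e(x)=0,\qquad S(x)=x\sigma. \]
In the generators $\sigma K^2$ and $xK$, this is one of the liftings of a quantum line in \cite{as}.

Put $c=\frac12(K+K^{-1})$ and $s=\frac12(K-K^{-1})$. Since $n$ is odd, $c$ is invertible. Put $z=x/(2c)$. From $x^2=4sc$ we get
\begin{equation}\label{z}
z^2=s/c,\qquad 1+z^2=K/c,\qquad 1-z^2=K^{-1}/c,\qquad S(z)=z\sigma .
\end{equation}
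The elements $z'=z\o1$ and $z''=\sigma\o z$ of $L\o L$ anticommute, and their squares $t'=z^2\o1$ and $t''=1\o z^2$ are central. Define
\[ J=1+z'z''=1\o 1+z\sigma\o z,\qquad \bar J=1-z'z''. \]
Since $\D(c)=c\o c+s\o s$, we have
\begin{equation}\label{JJ}
J\bar J=\bar JJ=1+t't''=(c\o c)^{-1}\D(c).
\end{equation}
In particular $J$ is invertible.

\begin{lemma}\label{twist}
We have $J\D(z)=z'+z''$, and $J$ is a twist of $L$.
\end{lemma}
\begin{proof}
By \eqref{z}, $\D(x)=2(c\o c)\big[(1-t'')z'+(1+t')z''\big]$. By \eqref{JJ}, this gives
\[ (1+t't'')\D(z)=(1-t'')z'+(1+t')z''. \]
Now $Jz'=z'-t'z''$ and $Jz''=z''+t''z'$. So $J$ times the right hand side equals $(1+t't'')(z'+z'')$, which proves the first claim. Using it, we find
\begin{align*}
(J\o1)(\D\o\id)(J)&=J\o1+(z'+z'')(\sigma\o\sigma)\o z,\\
(1\o J)(\id\o\D)(J)&=1\o J+z\sigma\o(z'+z'').
\end{align*}
Both are equal to $1\o1\o1+z\sigma\o z\o1+z\sigma\o\sigma\o z+1\o z\sigma\o z$. The counit conditions hold because $\e(z)=0$.
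\end{proof}

\subsection{Adjoining a twisted automorphism}
The assignments $\phi(K)=K^{-1}$, $\phi(\sigma)=\sigma$ and $\phi(x)=\ii x$ define an algebra automorphism of $L$. It fixes the invertible element $\sigma c$, and $\phi^2$ is conjugation by $\sigma c$. We may therefore form the following crossed product.

\begin{definition}
$H_n=L\oplus Lw$ is the algebra of dimension $8n$ with relations
\begin{equation}\label{rel}
wK=K^{-1}w,\qquad w\sigma=\sigma w,\qquad wx=\ii\,xw,\qquad w^2=\sigma c.
\end{equation}
\end{definition}

\begin{proposition}\label{hopf}
The Hopf algebra structure of $L$ extends to $H_n$ by
\[ \D(w)=(w\o w)J=w\o w+wz\sigma\o wz,\qquad \e(w)=1,\qquad S(w)=\sigma Kw. \]
\end{proposition}
\begin{proof}
Since $\phi(z)=\ii z$, the map $\phi\o\phi$ interchanges $J$ and $\bar J$. So $\D(w)=\bar J(w\o w)$ as well.

We first check that $\D$ respects \eqref{rel}. For the first two relations this holds because $J$ commutes with $K\o K$ and $\sigma\o\sigma$. The third is equivalent to $wz=\ii zw$. As $z'z''$ anticommutes with $z'+z''$, we have $(z'+z'')\bar J=J(z'+z'')$. Lemma \ref{twist} then gives
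\[ \D(w)\D(z)=(w\o w)(z'+z'')=\ii(z'+z'')(w\o w)=\ii J^{-1}(z'+z'')\bar J(w\o w)=\ii\D(z)\D(w). \]
For the fourth relation, \eqref{JJ} gives $\D(w)^2=(w^2\o w^2)\bar JJ=\D(\sigma c)$. Coassociativity on $w$ is the identity \eqref{tw}, and the counit axioms are clear.

Next, $S$ extends to an anti-homomorphism. Indeed $S(w)$ commutes with $\sigma$, and
\[ S(K)S(w)=\sigma w=S(w)S(K^{-1}),\qquad S(x)S(w)=Kxw=\ii S(w)S(x),\qquad S(w)^2=w^2=S(\sigma c). \]
It remains to check the antipode axioms on $w$. We have $S(w)w=Kc$ and $S(z\sigma)=-z$. By \eqref{z},
\[ S(w_1)w_2=Kc(1-z^2)=1,\qquad w_1S(w_2)=w(1-z^2)\sigma Kw=\sigma c^{-1}w^2=1. \qedhere\]
\end{proof}

\begin{corollary}\label{ord}
Theorem \ref{B}(1) holds, and $H_n$ is not semisimple.
\end{corollary}
\begin{proof}
The automorphism $S^2$ fixes $K$ and $\sigma$, while $S^2(x)=-x$ and $S^2(w)=K^2w$. So $S^2$ has order $2n$. As $H_n$ is not commutative, $S$ has order $4n$. The map $S^4$ is the identity on $L$ and is left multiplication by $K^4\neq1$ on $Lw$. Hence $\Tr(S^4)=4n$. Finally, $x$ generates a nonzero nilpotent ideal in the quotient of $H_n$ by the relation $K=1$.
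\end{proof}

\begin{remark}
Coproducts of the shape $(w\o w)J$ are familiar from the Kac--Paljutkin algebra and from quantum Weyl groups \cite{kr1}. According to \cite{zly}, Ng and Wang have recently classified the nonsemisimple Hopf algebras of dimension $24$. We have not seen that work. The algebra $H_3$ must occur in it, and we claim no priority for the existence of $H_3$.
\end{remark}

\section{The Morita class of $H_n$}
We do not enumerate the Morita class, whose module categories may form infinite families \cite{sy}. Instead we find an obstruction in the Drinfeld center.

\subsection{An obstruction}
\begin{proposition}\label{obs}
Let $\C$ be a finite tensor category without simple projective objects. Let $Q$ be a projective object of $\Z(\C)$ of Frobenius--Perron dimension $2$. Then every composition factor of $Q\o Q^*$ in $\Z(\C)$ is invertible.
\end{proposition}
\begin{proof}
For $T\in\Z(\C)$, let $b_{T,Y}:FT\o Y\to Y\o FT$ be the half-braiding. Call a subobject $E\subset FT$ \emph{$Y$-stable} if $b_{T,Y}$ maps $E\o Y$ into $Y\o E$. The class of objects $Y$ for which $E$ is $Y$-stable is closed under direct sums, quotients and tensor products. If it is all of $\C$, then $E$ is a subobject of $T$ in $\Z(\C)$. Indeed, the restricted maps are injective between objects of equal Frobenius--Perron dimension, so they are isomorphisms.

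\emph{Step 1.} By (T2), $FQ$ is projective of dimension $2$. By hypothesis it has no simple direct summand. So by (T3) there is a nonsplit exact sequence
\[ 0\to E\to FQ\to E'\to0 \]
with $E$ and $E'$ invertible. Put $\chi=E\o E'^*$ and $P=FQ\o E'^*$. Then $P$ is projective, and there is a nonsplit exact sequence
\begin{equation}\label{P}
0\to\chi\to P\to\1\to0 .
\end{equation}
By (T4), $\chi\not\cong\1$.

\emph{Step 2.} Let $Y$ be simple. The objects $FQ\o Y$ and $Y\o FQ$ are projective of length two, so they are not semisimple. Their socles are therefore $E\o Y$ and $Y\o E$. An isomorphism preserves socles, so $E$ is $Y$-stable. For the same reason $E'^*\subset FQ^*$ is $Y$-stable. Hence $\chi\subset F(Q\o Q^*)$ is $Y$-stable.

\emph{Step 3.} Let $\tau:Q\o Q^*\to\1$ be the braiding of $\Z(\C)$ followed by evaluation. It is an epimorphism. We have $\tau\circ\coev=0$, since otherwise $\1$ would be a simple projective object of $\C$. Define
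\[ V=\ker\tau/\operatorname{im}(\coev)\in\Z(\C). \]
The composition factors of $F(Q\o Q^*)$ are $\chi,\1,\1,\chi^*$. As $\chi\not\cong\1$, the subobject $\chi$ lies in $\ker\tau$ and meets $\operatorname{im}(\coev)$ in zero. We obtain an exact sequence
\[ 0\to\chi\to FV\to\chi^*\to0, \]
in which $\chi$ is $Y$-stable for every simple $Y$.

\emph{Step 4.} For any $Y\in\C$ consider the composite
\[ d_Y:\ \chi\o Y\longrightarrow FV\o Y\xrightarrow{\ b_{V,Y}\ }Y\o FV\longrightarrow Y\o\chi^* . \]
It is natural in $Y$, and it vanishes exactly when $\chi$ is $Y$-stable. By Step 3, $d_\chi=0$ and $d_{\1}=0$. Apply naturality to the two maps in \eqref{P}. The first shows that $d_P$ kills $\chi\o\chi$. The second shows that the image of $d_P$ lies in $\chi\o\chi^*$. So $d_P$ factors through a morphism
\[ \chi\o\1\longrightarrow\chi\o\chi^*\cong\1 , \]
which is zero because $\chi\not\cong\1$.

Thus $\chi$ is $P$-stable, and hence $(P\o X)$-stable for every simple $X$. The object $P\o X$ is projective and maps onto $X$, so every object of $\C$ is a quotient of a direct sum of such objects. It follows that $\chi$ is a subobject of $V$ in $\Z(\C)$. Hence $Q\o Q^*$ has a filtration in $\Z(\C)$ with four factors of dimension $1$.
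\end{proof}

\subsection{A two-dimensional projective Yetter--Drinfeld module}
Write $H=H_n$, and put
\[ e=\sigma K^{-1},\qquad f=x\sigma,\qquad Q=\k e\oplus\k f\subset H. \]

\begin{lemma}\label{Q}
$Q$ is a simple subobject of $H$ in $\YD(H)$, with
\begin{gather*}
\D(e)=e\o e,\qquad \D(f)=f\o e+K\o f,\\
K\triangleright e=\sigma\triangleright e=w\triangleright e=e,\qquad x\triangleright e=2f,\\
K\triangleright f=f,\qquad \sigma\triangleright f=-f,\qquad w\triangleright f=\ii f,\qquad x\triangleright f=0.
\end{gather*}
Moreover, $Q$ is projective both as an $H$-module and as an $H$-comodule.
\end{lemma}
\begin{proof}
The formulas for $\D$, $K$ and $\sigma$ are immediate. For $y\in L$ we have
\[ x\triangleright y=K(xy+\sigma yx\sigma),\qquad w\triangleright y=w(y+z\sigma yz\sigma)\sigma Kw. \]
The first formula gives $x\triangleright e=2f$ and $x\triangleright f=0$. The second, with \eqref{z}, gives
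\begin{align*}
w\triangleright e&=w(1+z^2)e\,\sigma Kw=wKc^{-1}w=e,\\
w\triangleright f&=w(1-z^2)f\,\sigma Kw=wxc^{-1}w=\ii f.
\end{align*}
The only nonzero proper submodule is $\k f$, and the only nonzero proper subcomodule is $\k e$. So $Q$ is simple in $\YD(H)$.

The idempotent $\frac1n\sum_jK^j$ is central in $H$. The corresponding direct factor of $H$ is the skew group algebra $\k[x]/(x^2)\rtimes\langle w\rangle$, where $w^2=\sigma$. Over this factor, $Q$ is induced from the trivial module of the cyclic group $\langle w\rangle$. So $Q$ is a projective $H$-module.

As a left comodule, $H=Lw\oplus\bigoplus_{g}Qg$, where $g$ runs over the group generated by $K$ and $\sigma$. So $Q$ is an injective comodule, and hence a projective one.
\end{proof}

\begin{proposition}\label{proj}
$Q$ is a projective object of $\YD(H)$.
\end{proposition}
\begin{proof}
Let $e^*,f^*$ be the basis of $Q^*$ dual to $e,f$, and let $T=Q\o Q^*$. We show that the integral $t=\Lambda\lambda$ of \eqref{int} does not annihilate $T$. Over each of $H$ and $H'$, the module $Q$ is indecomposable projective with two nonisomorphic one-dimensional composition factors. The same is true of its tensor product with any one-dimensional module.

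Over $H'$, the line $\k f^*=(Q/\k e)^*$ is a submodule of $Q^*$. So $T$ is the direct sum of $Q\o\k f^*$ and a copy of $Q\o(\k e)^*$. The first summand has trivial top, and its socle is spanned by $e\o f^*$. The second has trivial socle, and so has nontrivial top. By Lemma \ref{integrals}(1), $\lambda T=\k\,e\o f^*$.

Over $H$, restriction of functionals gives a surjection $T\to Q\o(\k f)^*$. The target is indecomposable projective with trivial socle. The image of $e\o f^*$ is outside its radical. By Lemma \ref{integrals}(2), $\Lambda(e\o f^*)\ne0$.

Choose $y\in T$ with $ty\ne0$. The vector $ty$ is invariant and $Q$ is simple, so after rescaling $ty=\coev(1)$. Thus $\coev$ factors through the regular module $D$, as $1\mapsto t\mapsto ty$. Since $\id_Q=(\id\o\operatorname{ev})(\coev\o\id)$, the identity of $Q$ factors through the projective module $D\o Q$.
\end{proof}

\begin{lemma}\label{noninv}
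$Q\o Q^*$ has a noninvertible composition factor in $\YD(H)$.
\end{lemma}
\begin{proof}
The composition factors of the comodule $Q$ are given by the group-like elements $\sigma K^{-1}$ and $K$. Those of the comodule $Q\o Q^*$ are therefore given by $1,1,\sigma K^2,\sigma K^{-2}$.

If the lemma were false, there would be a one-dimensional Yetter--Drinfeld module with coaction given by $g=\sigma K^2$. Let $\beta$ be its character. Then $\beta(z)=0$, since $z$ anticommutes with $\sigma$, and $\beta(w)\ne0$. So \eqref{yd} for $h=w$ reads $wg=gw$. This means $K^4=1$, which is false for odd $n\ge3$.
\end{proof}

\subsection{Proof of Theorem \ref{A}}
Let $\C$ be Morita equivalent to $\Rep H_n$. By (T1), $\Z(\C)$ is tensor equivalent to $\YD(H_n)$. By (T5) and Corollary \ref{ord}, $\C$ is not semisimple.

By Proposition \ref{proj} and Lemma \ref{noninv}, $\Z(\C)$ contains a projective object $Q$ of dimension $2$ such that $Q\o Q^*$ has a noninvertible composition factor. Proposition \ref{obs} now shows that $\C$ has a simple projective object. Statements (1) and (2) follow from Lemma \ref{sp}.

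For (3), a bosonization $R\#M'$ is a graded coalgebra, so its coradical lies in the degree zero part $M'$. If $R\neq\k$, then all its simple comodules lie in the proper tensor subcategory of $M'$-comodules. This contradicts (2). \qed

\begin{remark}
The algebra $H_n$ is an extension of the pointed Hopf algebra $L$ by a group of order two. We do not know whether every finite-dimensional quasi-Hopf algebra can be reached from categories with the Chevalley property when both Morita equivalences and extensions by finite groups are allowed. Theorem \ref{A} shows that the second operation cannot be omitted.
\end{remark}

\section{The antipode under gauge transformations}
For the twist of Lemma \ref{twist} we have $U=1-z^2=K^{-1}/c$, so $\eta=K^{-2}$. This element is central in $L$, so the twist does not change $S^2$ on $L$. It does change $S^2$ on a larger Hopf algebra in which $K$ is no longer central. In this section we use that observation in general.

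\subsection{Twisting one factor of a wreath product}
Let $A$ be a Hopf algebra and let $r\ge2$. Form the Hopf algebra
\[ W_r(A)=A^{\o r}\rtimes\langle\rho\rangle, \]
where $\rho$ is a group-like element of order $r$ that permutes the factors cyclically. Write $a_{[j]}$ for $a\in A$ placed in the $j$-th factor, so that $\rho a_{[j]}\rho^{-1}=a_{[j+1]}$. A twist $J$ of $A$ is regarded as a twist of $W_r(A)$ through the embedding $a\mapsto a_{[1]}$.

\begin{lemma}\label{wreath}
Suppose that the element $\eta$ of \eqref{eta} is group-like in $A$. Then, on $W_r(A)$,
\[ \ord S^2=\ord S_A^2,\qquad \ord (S^J)^2=\operatorname{lcm}(\ord S_A^2,\ \ord\eta). \]
\end{lemma}
\begin{proof}
The first equality holds because $S^2(\rho)=\rho$. Since $S^2(\eta)=\eta$, equation \eqref{eta} gives
\[ (S^J)^{2j}(h)=\eta_{[1]}^j\,S^{2j}(h)\,\eta_{[1]}^{-j}. \]
In particular $(S^J)^{2j}(\rho)=\eta_{[1]}^j\eta_{[2]}^{-j}\rho$. So $(S^J)^{2j}=\id$ forces $\eta^j=1$. When $\eta^j=1$, we have $(S^J)^{2j}=S^{2j}$.
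\end{proof}

For example, $W_2(L)$ is a pointed Hopf algebra of dimension $32n^2$ whose antipode has order $4$. After twisting by $1\o1+(z\sigma)_{[1]}\o z_{[1]}$, the order becomes $4n$.

\subsection{Doubles of quantum lines}
Let $q$ be a root of unity of order $N\ge2$, and let $m$ be a multiple of $N$. Let $B$ be the Hopf algebra of dimension $Nm$ generated by a group-like element $g$ and an element $y$, with
\[ g^m=1,\qquad gy=qyg,\qquad y^N=0,\qquad \D(y)=y\o1+g\o y. \]
Let $A(N,m)$ be the Drinfeld double of $B$. As a coalgebra it is a tensor product of two pointed coalgebras. So $A(N,m)$ and all $W_r(A(N,m))$ are pointed.

\begin{lemma}\label{double}
On $A(N,m)$ we have $\ord S^2=N$. Its $R$-matrix $\mathcal R$ is a twist, and the associated element $\eta$ is group-like of order $m/\gcd(m,N-1)$.
\end{lemma}
\begin{proof}
We have $S^2(y)=q^{-1}y$. So $S^2$ has order $N$ on $B$ and on its dual, and hence on the double.

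Every $R$-matrix satisfies \eqref{tw}, by the Yang--Baxter equation. Let $u=S(\mathcal R^2)\mathcal R^1$ be the Drinfeld element. Then $U=S(u)$ and $S^2(u)=u$, so $\eta=S(u)u^{-1}$; see \cite[\S2.1]{maj}. In the double of $B$, this element is $\alpha\o a$, where $\alpha\in B^*$ and $a\in B$ are the distinguished group-like elements \cite{kr2,rad2}. Conventions may replace these by their inverses, which does not affect the order. The group-like elements of the double form the direct product of those of $B^*$ and those of $B$.

A left integral in $B$ is $\Lambda=\sum_jg^jy^{N-1}$, and $\Lambda g=q\Lambda$. So $\alpha$ has order $N$. Let $\mu\in B^*$ be the coefficient of $y^{N-1}$ in the basis $\{g^jy^l\}$. The $q$-binomial formula gives $\mu(h_1)h_2=\mu(h)1$ and $h_1\mu(h_2)=\mu(h)g^{N-1}$. So $a=g^{N-1}$. Its order $m/\gcd(m,N-1)$ is a multiple of $N$, and the lemma follows.
\end{proof}

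\subsection{Proof of Theorem \ref{B}}
Part (1) is Corollary \ref{ord}. Below, $J$ denotes the $R$-matrix of the first factor.

For part (2), apply Lemmas \ref{wreath} and \ref{double} to $W_2(A(N,m))$ with $m=N(N-1)d$. For the last assertion of (2), use $W_p(A(p,p^2))$, which has dimension $p^{6p+1}$.

We turn to part (3). The antipode has finite order \cite{rad1}. So $\Tr(S^{-k})$ is obtained from $\Tr(S^k)$ by the field automorphism that inverts roots of unity, and we may assume $k\ge0$. For $k=0$ the trace is the dimension. For $k=1$ its invariance is proved in \cite{kmn}. For $k=2$ it equals the dimension if the algebra is semisimple, and is zero otherwise \cite{lr}.

Let $k=2j$ with $j\ge2$. By (2) there is a Hopf algebra with $\ord S^2=j$ and $\ord(S^J)^2=2j$. Then $\Tr(S^k)$ is the dimension. The map $(S^J)^k$ is an involution different from the identity, so its trace is smaller.

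Finally, let $k\ge3$ be odd, and take $A=A(k,k^2)$. Then $S_A^{2k}=\id$ and $\eta^k\ne1$. Both $S$ and $S^J$ preserve the decomposition
\[ W_2(A)=(A\o A)\oplus(A\o A)\rho. \]
Twisting $A$ by its $R$-matrix reverses the coproduct. So $S^J$ acts on the first summand as $S_A^{-1}\o S_A$. Since $S_A^{-k}=S_A^k$, the maps $S^k$ and $(S^J)^k$ agree there.

On the second summand,
\[ S^J\big((a\o b)\rho\big)=\big(\varphi(b)\o\psi(a)\big)\rho,\qquad \varphi(b)=US_A(b),\quad \psi(a)=S_A(a)U^{-1}. \]
A map of the form $a\o b\mapsto \varphi'(b)\o\psi'(a)$ has trace $\Tr(\varphi'\psi')$. As $k$ is odd, it follows that the trace of $(S^J)^k$ on this summand is $\Tr\big((\varphi\psi)^k\big)$. Now $\varphi\psi(a)=\eta S_A^2(a)$, so $(\varphi\psi)^k$ is left multiplication by $\eta^k\ne1$. Its trace is zero, because $A$ is free over the group algebra of $\langle\eta\rangle$ by the Nichols--Zoeller theorem \cite{nz}. The same computation with $U=1$ shows that $S^k$ has trace $\dim A$ on this summand. Therefore
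\[ \Tr(S^k)-\Tr\big((S^J)^k\big)=\dim A\ne0, \]
and the proof is complete. \qed

\end{document}
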